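\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\supp}{supp}

\title{The natural extension and the invariant density\\ of the Jacobi--Perron algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Jacobi--Perron map in dimension $d$ has a unique absolutely continuous invariant probability measure. For $d\geq 2$ no formula for its density is known. We prove that this density is not D-finite on any open set. In particular it is not piecewise rational or algebraic, and it is not a polynomial in algebraic functions and their logarithms and polylogarithms. We also prove that the domain of the usual projective model of the natural extension has measure zero. As consequences, ratios of consecutive denominators accumulate on a fixed compact null set, and Galois' criterion for pure periodicity does not extend to this algorithm.
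\end{abstract}

\section{Introduction}

The Gauss map $x\mapsto\{1/x\}$ preserves the measure $\ud x/(1+x)$. A good explanation of this formula comes from the \emph{natural extension} \cite{NIT}. One adds a coordinate $w$ which records the past, obtains a bijection of the unit square which preserves $\ud x\,\ud w/(1+xw)^2$, and integrates out $w$.

Arnoux and Nogueira \cite{AN} developed this method in higher dimension, where the kernel becomes $(1+x\cdot w)^{-(d+1)}$. It is closely related to Schweiger's dual algorithms \cite{Sch00}. It gives rational densities for the algorithms of Brun and Selmer, and it has been applied to several others (see \cite{AL,FG}). In each case the work consists in finding a domain of positive measure on which the extended map is bijective.

The oldest of these algorithms, that of Jacobi and Perron \cite{Pe}, has resisted the method. Schweiger \cite{Sch73} proved that it has an invariant density, and this density is piecewise analytic \cite{Br,BG}. Finding an explicit expression for it is a long-standing problem (see \cite{Sch00,BST}). To our knowledge it was not known for any $d\geq2$ whether the density is piecewise rational, or whether a domain as above exists.

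In this paper we answer both questions in the negative for every $d\geq 2$. The second answer is used to obtain the first. The density is an integral of the kernel against a measure carried by the fibers of the domain. This measure is singular but has Zariski dense support, and we show that these two properties rule out a D-finite system of differential equations.

\paragraph{Outline.}
The rest of this section contains the definitions and the statements. In \S\ref{cellsec} we describe the inverse branches and their transposes. In \S\ref{domainsec} we show that the natural extension domain is a null set, and in \S\ref{densitysec} we write the density as an integral over its fibers. The theorem on differential equations is proved in \S\ref{odesec}. The arithmetic consequences are in \S\ref{arithsec}.

\subsection{Basic definitions}

\subsubsection{The Jacobi--Perron map}
Fix $d\geq2$. Let $I$ be the set of $x\in(0,1)^d$ such that $1,x_1,\dots,x_d$ are linearly independent over $\Q$. It has full Lebesgue measure. The \emph{Jacobi--Perron map} $T:I\to I$ and the \emph{digit} of $x$ are
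\[
T(x)=\Big(\Big\{\frac{x_2}{x_1}\Big\},\dots,\Big\{\frac{x_d}{x_1}\Big\},\Big\{\frac1{x_1}\Big\}\Big),\qquad
a(x)=\Big(\Big\lfloor\frac{x_2}{x_1}\Big\rfloor,\dots,\Big\lfloor\frac{x_d}{x_1}\Big\rfloor,\Big\lfloor\frac1{x_1}\Big\rfloor\Big).
\]
Digits belong to $\A:=\{a\in\Z^d : a_d\geq1,\ 0\leq a_i\leq a_d\}$. We use one result from the metric theory.

\begin{thm}[Schweiger \cite{Sch73}]\label{schweiger}
The map $T$ has exactly one absolutely continuous invariant probability measure $\mu$, and $\mu$ is equivalent to Lebesgue measure.
\end{thm}

\noindent We denote the density of $\mu$ by $h$.

\subsubsection{The extended map}
For $a\in\A$ and $w\in[0,\infty)^d$ set
\begin{equation}\label{phidef}
D_a(w):=a_d+w_1+\sum_{i=1}^{d-1}a_iw_{i+1},\qquad
\varphi_a(w):=\frac{(w_2,\dots,w_d,1)}{D_a(w)} .
\end{equation}
We call the $\varphi_a$ the \emph{dual maps}. They come from the transposed matrices of the algorithm (see \S\ref{cellsec}). The \emph{extended map} on $I\times[0,\infty)^d$ is
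\[
\hat T(x,w):=\big(Tx,\varphi_{a(x)}(w)\big).
\]
This is the map to which the method of \cite{AN} applies.

\subsubsection{D-finite functions}
A formal power series in $d$ variables, or an analytic function on a connected open subset of $\R^d$, is \emph{D-finite} if its partial derivatives of all orders span a finite dimensional vector space over $\R(x_1,\dots,x_d)$. Equivalently, in each variable it satisfies a nontrivial linear ordinary differential equation whose coefficients are polynomials in $x_1,\dots,x_d$. The class is closed under sums and products. It contains the algebraic functions, as well as their logarithms, exponentials and polylogarithms \cite{Li89}. We will need a less obvious closure property.

\begin{thm}[Lipshitz \cite{Li88}]\label{lipshitz}
If the power series $\sum_\alpha b_\alpha z^\alpha$ and $\sum_\alpha c_\alpha z^\alpha$ in $d$ variables are D-finite, then so is $\sum_\alpha b_\alpha c_\alpha z^\alpha$.
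\end{thm}

\subsection{Statement of the results}

\begin{thm}\label{mainthm}
Let $d\geq2$. There is no nonempty open subset of $(0,1)^d$ on which $h$ agrees almost everywhere with a D-finite function.
\end{thm}

\noindent This is the sense in which we prove that $h$ has no closed form. Expressions outside the D-finite class, such as general infinite series, are not excluded.

\begin{thm}\label{nullthm}
Let $d\geq2$. If a Borel set $E\subset I\times[0,\infty)^d$ is contained in $\hat T(E)$ up to a Lebesgue null set, then $E$ is a null set. In particular, $\hat T$ does not restrict to a bijection of any Borel set of positive measure.
\end{thm}

\section{Inverse branches and dual maps}\label{cellsec}

\paragraph{The matrices.}
For $a\in\A$, let $M_a\in GL(d+1,\Z)$ act on column vectors by
\[
M_a(y_0,\dots,y_d)^t=(a_dy_0+y_d,\ y_0,\ a_1y_0+y_1,\ \dots,\ a_{d-1}y_0+y_{d-1})^t .
\]
Its action on row vectors is
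\begin{equation}\label{rowaction}
(w_0,\dots,w_d)M_a=\Big(a_dw_0+w_1+\sum_{i=1}^{d-1}a_iw_{i+1},\ w_2,\ \dots,\ w_d,\ w_0\Big).
\end{equation}
In the affine charts $y_0=1$ and $w_0=1$ these actions are
\[
\psi_a(y):=\frac{(1,\ a_1+y_1,\ \dots,\ a_{d-1}+y_{d-1})}{a_d+y_d}
\]
and $\varphi_a$ respectively. Both maps are injective. Since $\det M_a=\pm1$, the absolute values of their Jacobians are $(a_d+y_d)^{-(d+1)}$ and $D_a(w)^{-(d+1)}$.

Let $Q:=[0,1]^d$. As $D_a\geq a_d$, we have
\begin{equation}\label{corner}
\varphi_a(Q)\subset[0,1/a_d]^d\subset Q .
\end{equation}

\paragraph{Cells.}
The hyperplanes $x_i=x_j$ cut $(0,1)^d$ into $d!$ open simplices, which we call \emph{cells}. They cover $I$. Let $C_*:=\{0<x_1<\dots<x_d<1\}$. The following Markov property is well known.

\begin{lemma}\label{markov}
Let $C$ be a cell and $a\in\A$. Then $\psi_a(C)$ is either disjoint from $(0,1)^d$ or contained in a single cell, which we denote by $aC$. Let $\A(C)$ be the set of digits for which the second case occurs.
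\begin{enumerate}
\item The preimages under $T$ of $y\in C\cap I$ are the points $\psi_a(y)$ with $a\in\A(C)$, and $\psi_a(y)$ has digit $a$.
\item If $1\leq a_1<\dots<a_d$, then $a\in\A(C)$ and $aC=C_*$ for every cell $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in C$ the numbers $1,a_1+y_1,\dots,a_d+y_d$ are distinct, and their order depends only on $a$ and $C$. The point $\psi_a(y)$ lies in $(0,1)^d$ exactly when the last of them is the largest. The order of the others then determines its cell. This gives the first assertion and (2).

If $x=\psi_a(y)\in(0,1)^d$ with $y\in I$, then $x\in I$ because $M_a$ is invertible over $\Z$. Moreover $x_{i+1}/x_1=a_i+y_i$ for $i<d$ and $1/x_1=a_d+y_d$, so $a(x)=a$ and $Tx=y$. Conversely, every $x\in I$ equals $\psi_{a(x)}(Tx)$.
\end{proof}

\paragraph{The kernel.}
Put $k(x,w):=(1+x\cdot w)^{-(d+1)}$. On $Q\times Q$ it is bounded above by $1$ and below by $\kappa:=(d+1)^{-(d+1)}$. Evaluating the product $(1,w)M_a(1,y)^t$ in two ways gives
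\begin{equation}\label{kernel}
(a_d+y_d)^{-(d+1)}\,k(\psi_a(y),w)=D_a(w)^{-(d+1)}\,k(y,\varphi_a(w)).
\end{equation}
Let $m$ be the finite measure $k(x,w)\,\ud x\,\ud w$ on $I\times Q$. By (\ref{kernel}) and the formulas for the Jacobians,
\begin{equation}\label{branch}
m(\hat T E)=m(E)\qquad\text{for every Borel set }E\subset\{x : a(x)=a\}\times Q .
\end{equation}
Thus each branch of $\hat T$ preserves $m$. The images of different branches may overlap.

\section{The natural extension domain}\label{domainsec}

For each cell $C$ define Borel sets
\[
K_0(C):=Q,\qquad K_{n+1}(C):=\bigcup_{a\in\A(C)}\varphi_a\big(K_n(aC)\big),\qquad K(C):=\bigcap_{n\geq0}K_n(C).
\]
By (\ref{corner}) the sets $K_n(C)$ decrease with $n$. By Lemma \ref{markov},
\[
\Omega_n:=\hat T^n(I\times Q)=\bigcup_C\,(C\cap I)\times K_n(C).
\]
We call $\Omega:=\bigcap_n\Omega_n=\bigcup_C(C\cap I)\times K(C)$ the \emph{natural extension domain}.

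\begin{lemma}\label{onto}
We have $\hat T(\Omega)=\Omega$.
\end{lemma}

\begin{proof}
The inclusion $\hat T(\Omega)\subset\Omega$ is clear. Let $w\in K(C)$. Since $w\in K_1(C)$, we have $w_d>0$. By (\ref{corner}), only digits with $a_d\leq1/w_d$ can satisfy $w\in\varphi_a(Q)$, and there are finitely many of these. Hence a single $a\in\A(C)$ satisfies $w\in\varphi_a(K_n(aC))$ for infinitely many $n$, and so for all $n$. As $\varphi_a$ is injective, $w\in\varphi_a(K(aC))$.
\end{proof}

\begin{prop}\label{nullprop}
For every cell $C$, the set $K(C)$ has Lebesgue measure zero.
\end{prop}

\noindent The idea is to compare two volumes. A digit with $a_d\geq B$ occurs with probability of order $1/B$, while all such digits send the dual coordinate into a cube of volume $B^{-d}$. The first step, in which surjectivity forces injectivity, is used for interval maps by Arnoux and Schmidt \cite{AS}.

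\begin{proof}
Suppose that $m(\Omega)>0$, and let $E_a:=\{(x,w)\in\Omega : a(x)=a\}$. By Lemma \ref{onto} the sets $\hat T E_a$ have union $\Omega$. By (\ref{branch}),
\[
\sum_a m(\hat T E_a)=\sum_a m(E_a)=m(\Omega)<\infty .
\]
Hence the sets $\hat T E_a$ are pairwise disjoint up to null sets, and the restriction of $m$ to $\Omega$ is $\hat T$-invariant. Its projection to $I$ is $T$-invariant and absolutely continuous. By Theorem \ref{schweiger} this projection is $m(\Omega)\mu$, so it gives positive mass to $C_*$. Therefore $\Leb K(C_*)>0$.

Let $B$ be a positive integer and $F_B:=\bigcup_{a_d\geq B}E_a=\Omega\cap\{x_1\leq1/B\}$. By the disjointness just proved, together with (\ref{branch}) and (\ref{corner}),
\[
m(F_B)=m\Big(\bigcup_{a_d\geq B}\hat T E_a\Big)\leq m\big(I\times[0,1/B]^d\big)\leq B^{-d}.
\]
On the other hand, $C_*\cap\{x_1\leq1/B\}$ has volume $(1-(1-1/B)^d)/d!\geq1/(d!\,B)$. Thus
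\[
m(F_B)\geq\frac{\kappa\,\Leb K(C_*)}{d!\,B}.
\]
Since $d\geq2$, the two bounds are incompatible for large $B$. Hence $m(\Omega)=0$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nullthm}]
By (\ref{rowaction}), multiplying a nonnegative row vector by $M_a$ does not decrease its zeroth entry, and shifts the old zeroth entry into the last position. After $d$ multiplications all the other entries are earlier zeroth entries. It follows that $\hat T^d(I\times[0,\infty)^d)\subset I\times Q$. Since $\hat T$ sends null sets to null sets, for every $n$ we have $E\subset\hat T^{n+d}(E)\subset\Omega_n$ up to a null set. So $E\subset\Omega$ up to a null set, and Proposition \ref{nullprop} applies.
\end{proof}

\begin{rem}
For $d=1$ the two bounds for $m(F_B)$ have the same order, and the domain is the whole square. They also have the same order for the multiplicative algorithm of Brun. There one divides by the largest of the $x_i$, so a digit of size at least $B$ has probability of order $B^{-d}$.
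\end{rem}

\section{The density as an integral over the fibers}\label{densitysec}

Although the fibers $K(C)$ are null sets, we can recover $h$ by integrating the kernel over them against suitable measures. Measures attached to the transposed action are a standard tool for products of Jacobi--Perron matrices (compare \cite{BG}). The new point below is their singularity.

\begin{prop}\label{representation}
There are nonzero finite positive measures $\nu_C$ on $Q$, one for each cell, with the following properties.
\begin{enumerate}
\item For almost every $x\in C$ we have $h(x)=\int k(x,w)\,\ud\nu_C(w)$.
\item The measure $\nu_C$ is singular with respect to Lebesgue measure.
\item No nonzero polynomial vanishes on $\supp\nu_C$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{markov}, the transfer operator of $T$ is
\[
\mathcal Lf(y)=\sum_{a\in\A(C)}(a_d+y_d)^{-(d+1)}f(\psi_a(y)),\qquad y\in C .
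\]
For a family $\nu=(\nu_C)$ of finite positive measures on $Q$, let $\mathcal F\nu$ be the function equal to $\int k(x,w)\,\ud\nu_C(w)$ on each cell $C$. Define a new family by
\begin{equation}\label{Pdef}
(\mathcal P\nu)_C:=\sum_{a\in\A(C)}(\varphi_a)_*\big(D_a^{-(d+1)}\,\nu_{aC}\big).
\end{equation}
There are $(b+1)^{d-1}$ digits with $a_d=b$, and $D_a\geq a_d$. So $\sum_aD_a^{-(d+1)}$ converges uniformly on $Q$, and $\mathcal P$ is weak$^*$ continuous. Identity (\ref{kernel}) says that $\mathcal L\mathcal F\nu=\mathcal F\mathcal P\nu$.

Consider the families with $\int\mathcal F\nu\,\ud x=1$. Since $k$ is continuous and $\kappa\leq k\leq1$, they form a nonempty weak$^*$ compact convex set. This set is preserved by $\mathcal P$, because $\mathcal L$ preserves integrals. A limit point of Ces\`aro averages of iterates gives a family $\nu$ in it with $\mathcal P\nu=\nu$. Then $\mathcal F\nu$ is an invariant probability density, so it equals $h$ almost everywhere by Theorem \ref{schweiger}. This proves (1). Each $\nu_C$ is nonzero because $\mu(C)>0$.

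By induction on $n$, the equation $\nu=\mathcal P\nu$ shows that $\nu_C$ is carried by $K_n(C)$. Hence it is carried by $K(C)$, and (2) follows from Proposition \ref{nullprop}.

For (3), let $\A_*$ be the set of digits with $1\leq a_1<\dots<a_d$. By (\ref{Pdef}) and Lemma \ref{markov}(2),
\begin{equation}\label{suppincl}
\varphi_a(\supp\nu_{C_*})\subset\supp\nu_C\qquad\text{for all }a\in\A_*\text{ and all cells }C .
\end{equation}
Suppose that a polynomial vanishes on $\supp\nu_C$, and let $P(w_0,\dots,w_d)$ be its homogenization. Fix $w\in\supp\nu_{C_*}$. Given $a^1,\dots,a^{d+1}\in\A_*$, let $t_j$ be the zeroth entry of $(1,w)M_{a^1}\cdots M_{a^j}$. By (\ref{rowaction}),
\[
(1,w)M_{a^1}\cdots M_{a^{d+1}}=(t_{d+1},t_1,\dots,t_d),
\]
and $P$ vanishes at this vector by (\ref{suppincl}). When $a^1,\dots,a^{j-1}$ are fixed, $t_j$ takes infinitely many values, since the last entry of $a^j$ can be arbitrarily large.

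Varying $a^{d+1}$ shows that all coefficients of $P$, viewed as a polynomial in $w_0$, vanish at $(t_1,\dots,t_d)$. Varying $a^d$ shows that their coefficients, as polynomials in $w_d$, vanish at $(t_1,\dots,t_{d-1})$. Continuing down to $a^1$, we find that $P=0$.
\end{proof}

\section{Differential equations and singular measures}\label{odesec}

The next statement involves no dynamics.

\begin{prop}\label{criterion}
Let $\nu$ be a nonzero finite positive measure on $Q$ which is singular with respect to Lebesgue measure. Suppose that
\[
f(x):=\int(1+x\cdot w)^{-(d+1)}\,\ud\nu(w)
\]
is D-finite on some nonempty connected open subset of $(0,1)^d$. Then a nonzero polynomial vanishes on $\supp\nu$.
\end{prop}

\noindent We first deduce the main theorem from it.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Suppose that $h$ agrees almost everywhere with a D-finite function on a nonempty open set. We may take this set to be a ball contained in a cell $C$. By Proposition \ref{representation}(1) and continuity, the function equals $\int k(x,w)\,\ud\nu_C(w)$ on the ball. By Proposition \ref{representation}(2), we can apply Proposition \ref{criterion} to $\nu_C$. Its conclusion contradicts Proposition \ref{representation}(3).
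\end{proof}

To prove Proposition \ref{criterion} we transfer the differential equations from $f$ to the Laplace transform
\[
L(z):=\int e^{z\cdot w}\,\ud\nu(w),
\]
and then to $\nu$ itself. The hypotheses of the proposition are in force in the next three lemmas.

\begin{lemma}\label{laplace}
The Taylor series at the origin of the entire function $L$ is D-finite.
\end{lemma}

\begin{proof}
The function $f$ is analytic on the convex open set $\{x : 1+x\cdot w>0\text{ for all }w\in Q\}$, which contains $Q$. By analytic continuation it satisfies its differential equations throughout this set. So its Taylor series at the origin is D-finite.

Put $s=d+1$, $(s)_n=s(s+1)\cdots(s+n-1)$ and $c_\alpha=\frac1{\alpha!}\int w^\alpha\,\ud\nu$. Then
\[
f(-z)=\sum_\alpha(s)_{|\alpha|}\,c_\alpha z^\alpha,\qquad L(z)=\sum_\alpha c_\alpha z^\alpha .
\]
By Theorem \ref{lipshitz}, it is enough to show that $G(z):=\sum_\alpha z^\alpha/(s)_{|\alpha|}$ is D-finite. Let $g(t):=\sum_nt^n/(s)_n$, which satisfies $tg''+(s-t)g'-g=0$. The identity
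\[
\sum_{|\alpha|=n}z^\alpha=\sum_{i=1}^d\frac{z_i^{n+d-1}}{\prod_{j\neq i}(z_i-z_j)}
\qquad\text{gives}\qquad
G(z)=\sum_{i=1}^d\frac{z_i^{d-1}\,g(z_i)}{\prod_{j\neq i}(z_i-z_j)} .
\]
Thus all derivatives of $G$ lie in the $\R(z)$-span of the $2d$ functions $g(z_i)$, $g'(z_i)$.
\end{proof}

The second step is the dimension count familiar from Bernstein's theory of holonomic modules, also used in \cite{Li88}.

\begin{lemma}\label{odelemma}
For each $i\in\{1,\dots,d\}$ there are $r\geq0$ and polynomials $p_0,\dots,p_r$ in $w$, with $p_r\neq0$, such that
\begin{equation}\label{weakode}
\sum_{j=0}^r\int p_j(w)\,\frac{\partial^ju}{\partial w_i^j}(w)\,\ud\nu(w)=0\qquad\text{for all }u\in C^\infty(\R^d).
\end{equation}
\end{lemma}

\begin{proof}
Let $L_1=L,L_2,\dots,L_\ell$ be a basis of the $\R(z)$-span of the derivatives of $L$. The first derivatives of the $L_j$ are linear combinations of the $L_j$ with rational coefficients. Write these coefficients over a common denominator $p$, and let $e$ bound the degrees of $p$ and of all the numerators.

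By induction, $p^{|\beta|}\partial^\beta L$ is a combination of the $L_j$ with polynomial coefficients of degree at most $e|\beta|$. Hence, for $j+|\beta|\leq N$, the series $p^Nz_i^j\partial^\beta L$ is such a combination with coefficients of degree at most $(e+1)N$. These combinations form a real vector space of dimension $O(N^d)$. The number of pairs $(j,\beta)$ is $\binom{N+d+1}{d+1}$. For large $N$ there is therefore a nontrivial linear relation among the $z_i^j\partial^\beta L$, which we write as
\[
\sum_{j=0}^rz_i^j\,p_j(\partial)L=0,\qquad p_r\neq0 .
\]
Since $p_j(\partial)L(z)=\int p_j(w)e^{z\cdot w}\,\ud\nu(w)$, this is (\ref{weakode}) for $u=e^{z\cdot w}$ and all $z\in\mathbb C^d$. The left side of (\ref{weakode}) is a compactly supported distribution in $u$. Its Fourier transform vanishes, so it is zero.
\end{proof}

Let $R$ be the product of the $d$ leading polynomials $p_r$ given by Lemma \ref{odelemma}, one for each $i$. Let $U:=\{w\in\R^d : R(w)\neq0\}$.

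\begin{lemma}\label{smooth}
For every $\chi\in C_c^\infty(U)$, the measure $\chi\nu$ has a smooth density.
\end{lemma}

\begin{proof}
Write $\widehat{\chi\nu}(\xi)=\int\chi(w)e^{\mathrm i\xi\cdot w}\,\ud\nu(w)$ and fix $i$. Apply (\ref{weakode}) to $u=(\chi/p_r)e^{\mathrm i\xi\cdot w}$ and collect the powers of $\xi_i$. We obtain
\[
(\mathrm i\xi_i)^r\,\widehat{\chi\nu}(\xi)+\sum_{j=0}^{r-1}(\mathrm i\xi_i)^j\,\widehat{\chi_j\nu}(\xi)=0,
\]
where the functions $\chi_j\in C_c^\infty(U)$ do not depend on $\xi$. For $|\xi_i|\geq1$ this gives
\[
|\widehat{\chi\nu}(\xi)|\leq|\xi_i|^{-1}\sum_{j<r}|\widehat{\chi_j\nu}(\xi)| .
\]
All these Fourier transforms are bounded. By induction on $n$, carried out for all $\chi\in C_c^\infty(U)$ together, we get $\widehat{\chi\nu}(\xi)=O((1+|\xi_i|)^{-n})$ uniformly in $\xi$, for every $n$. This holds for each $i$, so $\widehat{\chi\nu}$ decreases faster than any power of $|\xi|$.
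\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
For $\chi\in C_c^\infty(U)$, the measure $\chi\nu$ is singular by hypothesis and absolutely continuous by Lemma \ref{smooth}. It is therefore zero. Hence $\nu(U)=0$, and the nonzero polynomial $R$ vanishes on $\supp\nu$.
\end{proof}

\section{Denominators and purely periodic expansions}\label{arithsec}

Define the compact set
\[
\mathcal K:=\bigcap_{n\geq0}\ \bigcup_C\ \overline{K_n(C)}\ \subset\ Q .
\]

\begin{lemma}\label{closure}
The set $\mathcal K$ has measure zero. In particular it is nowhere dense.
\end{lemma}

\begin{proof}
By (\ref{corner}), each neighborhood of $0$ contains all but finitely many of the sets $\varphi_a(Q)$. Hence
\[
\overline{K_{n+1}(C)}\subset\{0\}\cup\bigcup_{a\in\A(C)}\varphi_a\big(\overline{K_n(aC)}\big).
\]
By induction, $\overline{K_n(C)}\setminus K_n(C)$ is countable. The sets $K_n(C)$ decrease and there are finitely many cells, so $\mathcal K$ differs from $\bigcup_CK(C)$ by a countable set. Now apply Proposition \ref{nullprop}.
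\end{proof}

\paragraph{Ratios of denominators.}
Let $x\in I$ have digits $a^n=a(T^{n-1}x)$. The denominators $q_n$ of its convergents are given by
\[
(1,0,\dots,0)M_{a^1}\cdots M_{a^n}=(q_n,q_{n-d},\dots,q_{n-1}).
\]
For the ordinary continued fraction, the ratios $q_{n-1}/q_n$ are dense in $[0,1]$ for almost every $x$. In higher dimension the situation is different.

\begin{cor}
For every $x\in I$, all accumulation points of the sequence $(q_{n-d}/q_n,\dots,q_{n-1}/q_n)$ lie in the null set $\mathcal K$.
\end{cor}

\begin{proof}
The $n$th term is the second component of $\hat T^n(x,0)$, so it lies in $\bigcup_CK_n(C)$.
\end{proof}

\paragraph{Galois' criterion.}
Let $F\subset\R$ be a number field of degree $d+1$, and let $x\in I\cap F^d$, so that $x_0=1,x_1,\dots,x_d$ is a basis of $F$. Let $x_0^*,\dots,x_d^*$ be the dual basis for the trace form, and put $x^*:=(x_1^*/x_0^*,\dots,x_d^*/x_0^*)$. When $d=1$, Galois' theorem says that $x$ has a purely periodic expansion exactly when $x^*\in(0,1)$. For $d\geq2$ no nonempty open condition on $(x,x^*)$ is even sufficient.

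\begin{cor}\label{galois}
If $T^nx=x$ for some $n\geq1$, then $x^*\in\mathcal K$. Consequently, for each $F$, every nonempty open subset of $(0,1)^d\times\R^d$ contains a pair $(x,x^*)$ such that the expansion of $x$ is not purely periodic.
\end{cor}

\begin{proof}
Let $M=M_{a^1}\cdots M_{a^n}$. Then $M(1,x)^t=\lambda(1,x)^t$ for some positive $\lambda\in F$. Every $M_a$ dominates $M_{(0,\dots,0,1)}$ entrywise, and the latter is the adjacency matrix of a cycle with a loop. So $M$ is primitive, and $\lambda$ is a simple eigenvalue.

By Brouwer's theorem, $\varphi_{a^n}\circ\dots\circ\varphi_{a^1}$ has a fixed point $w\in Q$. The pair $(x,w)$ is periodic under $\hat T$, so it lies in $\Omega$ and $w\in\mathcal K$. The vector $(1,w)$ is a left eigenvector of $M$. Its eigenvalue is $\lambda$, because $1+x\cdot w\neq0$. Since $M_{ij}=\operatorname{Tr}(\lambda x_ix_j^*)$, the dual basis is also a left eigenvector with eigenvalue $\lambda$. Thus $w=x^*$.

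A change of basis $A\in GL(d+1,\Q)$ multiplies the basis by $A$ on the left and the dual basis by $A^{-1}$ on the right. This group is dense in $GL(d+1,\R)$, which acts transitively on pairs consisting of a line and a hyperplane not containing it. As $\sum_ix_ix_i^*=1$, it follows that the pairs $(x,x^*)$ coming from $F$ are dense in $(0,1)^d\times\R^d$. The last assertion now follows from Lemma \ref{closure}.
\end{proof}

\begin{rem}
Corollary \ref{galois} concerns pure periodicity. It does not decide Jacobi's question of whether every basis of a real cubic field has an eventually periodic expansion, because $\hat T$ is not injective and an orbit could enter $\Omega$ after many steps.
\end{rem}

\begin{thebibliography}{BST}

\bibitem[AL]{AL} P.~Arnoux and S.~Labb\'e, On some symmetric multidimensional continued fraction algorithms, \emph{Ergodic Theory Dynam. Systems} 38 (2018).

\bibitem[AN]{AN} P.~Arnoux and A.~Nogueira, Mesures de Gauss pour des algorithmes de fractions continues multidimensionnelles, \emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1993).

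\bibitem[AS]{AS} P.~Arnoux and T.~A.~Schmidt, Natural extensions and Gauss measures for piecewise homographic continued fractions, \emph{Bull. Soc. Math. France} 147 (2019).

\bibitem[BST]{BST} V.~Berth\'e, W.~Steiner and J.~M.~Thuswaldner, On the second Lyapunov exponent of some multidimensional continued fraction algorithms, \emph{Math. Comp.} 90 (2021).

\bibitem[Br]{Br} A.~Broise, Fractions continues multidimensionnelles et lois stables, \emph{Bull. Soc. Math. France} 124 (1996).

\bibitem[BG]{BG} A.~Broise-Alamichel and Y.~Guivarc'h, Exposants caract\'eristiques de l'algorithme de Jacobi--Perron et de la transformation associ\'ee, \emph{Ann. Inst. Fourier} 51 (2001).

\bibitem[FG]{FG} J.~Fox and T.~Garrity, The natural extension for the triangle map (a multi-dimensional continued fraction) with an internal symmetry from Young conjugation, arXiv:2606.28014.

\bibitem[Li88]{Li88} L.~Lipshitz, The diagonal of a D-finite power series is D-finite, \emph{J. Algebra} 113 (1988).

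\bibitem[Li89]{Li89} L.~Lipshitz, D-finite power series, \emph{J. Algebra} 122 (1989).

\bibitem[NIT]{NIT} H.~Nakada, S.~Ito and S.~Tanaka, On the invariant measure for the transformations associated with some real continued-fractions, \emph{Keio Engrg. Rep.} 30 (1977).

\bibitem[Pe]{Pe} O.~Perron, Grundlagen f\"ur eine Theorie des Jacobischen Kettenbruchalgorithmus, \emph{Math. Ann.} 64 (1907).

\bibitem[Sch73]{Sch73} F.~Schweiger, \emph{The Metrical Theory of Jacobi--Perron Algorithm}, Lecture Notes in Math. 334, Springer, 1973.

\bibitem[Sch00]{Sch00} F.~Schweiger, \emph{Multidimensional Continued Fractions}, Oxford University Press, 2000.

\end{thebibliography}

\end{document}
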